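\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[colorlinks]{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\oB}{\mathrm{B}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\BSG}{\mathrm{BSG}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BSTop}{\mathrm{BSTop}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\BSp}{\mathrm{BSp}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\BlockHomeo}{\widetilde{\mathrm{Homeo}}}
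\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\interior}{\mathrm{int}}
\newcommand{\us}[1]{{}^{*}\!#1}
\newcommand{\half}{[\tfrac12]}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Surgery and pseudoisotopy theory beyond the stable range}
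\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact simply connected spin manifold $M$ of dimension at least $11$, we show that the map from the structure space $\mathrm{hAut}_\partial(M)/\mathrm{Homeo}_\partial(M)$ to its block analogue has a section after looping eight times and completing at any odd prime. The splitting of this space into a surgery part and a pseudoisotopy part, found by Burghelea and Lashof in the concordance stable range, therefore persists in arbitrarily high degrees. The proof combines Miller's solution of the Sullivan conjecture with a homological comparison between spaces of self-embeddings and congruence subgroups of $\mathrm{Sp}_{2g}(\mathbf{Z})$.
\end{abstract}

\maketitle

The group of homeomorphisms of a compact $d$-manifold $M$ is traditionally studied through the \emph{structure space}
\[\cS(M)=\hAut_\partial(M)/\Homeo_\partial(M),\]
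which classifies $M$-bundles with a fibre homotopy trivialisation, relative to the boundary. Using block homeomorphisms instead gives a space $\widetilde{\cS}(M)$ and a fibre sequence
\begin{equation}\label{equ:fundamental}
\BlockHomeo_\partial(M)/\Homeo_\partial(M)\lra\cS(M)\lra\widetilde{\cS}(M).
\end{equation}
Its base is computed in all degrees by surgery theory, and its fibre is the subject of pseudoisotopy theory. How the two fit together is understood in the concordance stable range, which for smoothable $M$ is at least $\min(\frac{d-4}{3},\frac{d-7}{2})$ by Igusa's theorem \cite{Igusa}. In this range, Burghelea and Lashof \cite{BL82} showed that \eqref{equ:fundamental} splits after looping and inverting $2$, and Weiss and Williams described the twisting at the prime $2$ (see \cite{WW} for a survey). Both results depend on stabilising the dimension. Krannich \cite{Krannich} found a way to reach pseudoisotopies of discs without doing so, by comparing automorphisms of manifolds of large genus with arithmetic groups. His comparison holds in degrees up to about $d$, at primes that are large with respect to the degree.

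In this work, we use a comparison of this kind that is valid in all degrees, and deduce that the splitting of \eqref{equ:fundamental} does not depend on a stable range. We write $\Omega^r_p$ for the $p$-completed $r$-fold loop space (see Section~\ref{sec:completions}).

\begin{bigthm}\label{thm:main}
Let $M$ be a compact smooth simply connected spin manifold of dimension $d\ge11$. For every odd prime $p$, the map $\Omega^8_p\cS(M)\ra\Omega^8_p\widetilde{\cS}(M)$ has a section, and
\[\Omega^8_p\cS(M)\simeq\Omega^8_p\widetilde{\cS}(M)\times\Omega^8_p\big(\BlockHomeo_\partial(M)/\Homeo_\partial(M)\big).\]
\end{bigthm}

\begin{nrem}The same holds for $6\le d\le10$ under a condition on the tangent bundle, satisfied for instance if $M$ is stably parallelisable (see Theorem~\ref{thm:technical}). The analogue for diffeomorphisms is false, although it is true in the stable range (see Remark~\ref{rem:smooth}).
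\end{nrem}

Let $M^\circ$ be the complement of an open disc in the interior of $M$. Together with Sullivan's description of $\G/\Top$ and, in degrees below $8$, the result of Burghelea and Lashof, Theorem~\ref{thm:main} has the following consequence.

\begin{bigcor}\label{cor:groups}
For $M$ as in Theorem~\ref{thm:main}, the sequence \eqref{equ:fundamental} induces a decomposition
\[\pi_j\cS(M)\half\cong\KO^{-j}(M^\circ,\partial M)\half\oplus\pi_j\big(\BlockHomeo_\partial(M)/\Homeo_\partial(M)\big)\half\]
for all $j\ge8$. If $d\ge31$, it does so for all $j\ge2$.
\end{bigcor}

In geometric terms, every fibre homotopy trivial block bundle over $S^j$ with fibre $M$ becomes equivalent to a fibre bundle after pulling back along a self-map of $S^j$ whose degree is a power of $2$, however large $j$ is compared to $d$.

\bigskip

The proof rests on two results, one local and one global, which we state next.

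\subsection*{Euclidean bundles}
Let $\G/\Top(d)$ be the homotopy fibre of $\BSTop(d)\ra\BSG$. It classifies $\bfR^d$-bundles with a stable fibre homotopy trivialisation.

\begin{bigthm}\label{thm:section}
For $d\ge6$ and odd primes $p$, the stabilisation map
\[\Omega^6_p(\G/\Top(d))\lra\Omega^6_p(\G/\Top)\]
has a section.
\end{bigthm}

The rational shadow of this statement is the existence of Pontryagin classes of Euclidean bundles in degrees where they vanish for vector bundles. This was discovered by Weiss \cite{WeissPontryagin} and developed in \cite{KRW,GRW,KK25}.

\subsection*{Homeomorphisms and their derivatives}
Let $\cG(M)$ be the group of automorphisms of the \emph{topological} tangent bundle of $M^\circ$ that cover the identity and are trivial over $\partial M$. A point of $\Omega\cS(M)$ is a homeomorphism with a homotopy to the identity, so taking derivatives defines a map
\[\der\colon\Omega\cS(M)\lra\cG(M).\]
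From the point of view of classifying spaces of finite groups, this map satisfies an $h$-principle.

\begin{bigthm}\label{thm:hprinciple}
Let $M$ be a compact smooth simply connected spin manifold of dimension $d\ge6$, and let $F$ be the homotopy fibre of $\der$. Then $\Map_*(\oB G,F)$ is contractible for all finite groups $G$, and $\pi_iF$ is finitely generated for $i\ge2$.
\end{bigthm}

\begin{nrem}The closest precursor of our results is due to Krannich and Kupers \cite{KK25}. They construct a rational section of the looped map $\oB\Top(d)\ra\oB\Top$ for $d\ge6$, and a rational decomposition of spaces of homeomorphisms that produces bundles with prescribed Pontryagin classes. Theorems~\ref{thm:section} and~\ref{thm:hprinciple} are $p$-adic counterparts of these two results. Their argument uses the rational homotopy theory of the little discs operad, which plays no role here.
\end{nrem}

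\subsection*{Idea of proof}
Surgery theory identifies $\widetilde{\cS}(M)$ with a space of maps from $M^\circ$ to $\G/\Top$. Theorem~\ref{thm:section} turns such maps into automorphisms of the unstable tangent bundle, and the obstruction to realising these by homeomorphisms is a map to a loop space of $F$. Its source is an \emph{infinite loop space}. After $p$-completion such spaces are built from $\oB\bfZ/p$, so the obstruction vanishes by Theorem~\ref{thm:hprinciple}. The steps are as follows.
\begin{enumerate}
\item In Section~\ref{sec:derivative}, we deduce Theorem~\ref{thm:hprinciple} from embedding calculus and Miller's theorem, by trading handles in the manner of \cite{KKDisc}.
\item Section~\ref{sec:embeddings} follows Weiss in mapping a moduli space $E_g$ of framed self-embeddings of $\sharp^g(S^3\times S^3)\setminus\interior(D^6)$ to $\Omega^6(\G/\Top(6))$. The group $\pi_1E_g$ has finite index in $\Sp_{2g}(\bfZ)$.
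\item In \cite{Krannich}, the higher homotopy groups of an automorphism space are discarded by vanishing theorems, and this is the source of the range. In Section~\ref{sec:infinitesimal}, we instead show that $E_g\ra\oB\pi_1E_g$ has a $p$-adic section over an infinitely deep congruence subgroup. This converts classes in the symplectic $K$-theory of $\bfZ$ that vanish over $\widehat{\bfZ}$ into Euclidean bundles.
\item The $E_8$-form is hyperbolic over $\widehat{\bfZ}$, so there are enough such classes. This proves Theorem~\ref{thm:section} in Section~\ref{sec:proofsection}, and we assemble the pieces in Section~\ref{sec:proofmain}.
\end{enumerate}

\subsection*{Outlook}
We do not compute the second factor in Theorem~\ref{thm:main}. The hypotheses that $M$ is simply connected and spin enter through Theorem~\ref{thm:hprinciple}. We do not know whether the splitting holds without them.

\tableofcontents

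\section{Preliminaries}
We collect what we need about completions, the Sullivan conjecture, and embedding calculus. Limits and colimits of spaces are homotopy limits and colimits, a space has \emph{finite type} if its homotopy groups are finitely generated, and $p$ is an odd prime.

\subsection{Completions}\label{sec:completions}
A \emph{$p$-equivalence} is a map inducing an isomorphism on $\oH_*(-;\bfF_p)$. It also induces an isomorphism on cohomology with coefficients in finitely generated $\bfZ_p$-modules. We write $L$ for Bousfield's localisation at these maps \cite{Bousfield}. On connected simple spaces it is $p$-completion, and in finite type it tensors homotopy groups with $\bfZ_p$. Let $F_sY$ be the $s$-truncation of the $s$th stage of the Bousfield--Kan $\bfF_p$-tower \cite{BK}. If $Y$ is $1$-connected of finite type, then $F_sY$ is $1$-connected, its homotopy groups are finite $p$-groups, and $LY\simeq\lim_sF_sY$.

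For $r\ge3$, let $P^r$ be the cofibre of $S^{r-1}\ra S^{r-1}[1/p]$ and set
\[\Omega^r_pY=\Map_*(P^r,Y).\]
This functor preserves limits and satisfies $\Omega\Omega^r_p\simeq\Omega^{r+1}_p\simeq\Omega^r_p\Omega$. The group $\pi_i\Omega^r_pY$ is an extension of $\Hom(\bfZ/p^\infty,\pi_{r+i-1}Y)$ by $\Ext(\bfZ/p^\infty,\pi_{r+i}Y)$. Hence $\Omega^r_pY$ is $L$-local, and if the higher homotopy groups of $Y$ are finitely generated, then $\pi_i\Omega^r_pY\cong\pi_{r+i}Y\otimes\bfZ_p$.

\subsection{Thin spaces}
We call a pointed space $Y$ \emph{thin} if $\Map_*(\oB G,Y)$ is contractible for all finite groups $G$ and $\pi_iY$ is finitely generated for $i\ge2$. This depends only on the component of the base point. Thin spaces are closed under finite limits, and the total space of a fibration with thin base and fibre is thin.

Miller's theorem \cite{Miller} says that $\Map_*(\oB G,Y)\simeq*$ for finite $G$ and finite-dimensional complexes $Y$. Compact manifolds whose components have finite fundamental group are therefore thin. So are spaces of sections of bundles with such fibres over finite complexes, relative to a subcomplex.

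\begin{lem}\label{lem:null}
If $Y$ is thin and $X$ is a $1$-connected infinite loop space, then every pointed map $X\ra\Omega^r_pY$ is nullhomotopic.
\end{lem}
\begin{proof}
The target is $L$-local and $\Map_*(\oB\bfZ/p,\Omega^r_pY)$ is contractible, so the map factors through the $p$-completion of the $\oB\bfZ/p$-nullification of $X$. This is the localisation studied by Neisendorfer \cite{Neisendorfer}. By a theorem of McGibbon \cite{McGibbon}, it is contractible for connected infinite loop spaces with torsion fundamental group.
\end{proof}

\subsection{Finite presheaves}
A presheaf of spaces on a small $\infty$-category $\cC$ is \emph{finite} if it is obtained from $\varnothing$ by attaching finitely many cells $D^i\times h_V$ along $S^{i-1}\times h_V$, where $h_V$ is representable. Finite presheaves are closed under finite colimits. We apply $L$ and $F_s$ to presheaves objectwise. The next lemma adapts an argument of Sullivan \cite{Sullivan}; see \cite{Mezher,KKM} for related uses in embedding calculus.

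\begin{lem}\label{lem:completion}
Let $X$ be a finite presheaf, and $Y$ a presheaf whose values are $1$-connected of finite type.
\begin{enumerate}
\item For $j\ge1$ and any base point, the group $\pi_j\Map(X,Y)$ is finitely generated nilpotent, and its map to $\pi_j\Map(X,LY)$ is the pro-$p$ completion.
\item The sets $\pi_0\Map(X,F_sY)$ are finite, and their limit is $\pi_0\Map(X,LY)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the number of cells. If $X'$ is obtained from $X$ by attaching $D^i\times h_V$, then $\Map(X',Y)\ra\Map(X,Y)$ is pulled back from $Y(V)\ra\Map(S^{i-1},Y(V))$, and its nonempty fibres are equivalent to $\Omega^iY(V)$. Since $Y(V)$ is $1$-connected, we obtain for $j\ge1$ exact sequences of groups
\[\pi_{j+1}\Map(X,Y)\ra\pi_{j+i}Y(V)\ra\pi_j\Map(X',Y)\ra\pi_j\Map(X,Y)\ra\pi_{j+i-1}Y(V)\]
in which the second map has central image. Thus $\pi_j\Map(X',Y)$ is finitely generated nilpotent. Applied to $F_sY$, the same argument shows that $\Map(X',F_sY)$ has finitely many components and that its homotopy groups are finite $p$-groups. The $\lim^1$-terms for this tower therefore vanish, which gives (ii) and shows that $\pi_j\Map(X',LY)$ is a pro-$p$ group. Pro-$p$ completion is exact on finitely generated nilpotent groups, so the five lemma finishes the proof of (i).
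\end{proof}

\subsection{Embedding calculus}\label{sec:calculus}
Consider smooth $d$-manifolds with a fixed boundary $\partial_0$, and embeddings that are the identity near $\partial_0$. Let $\Disc_{\le k}$ be the full subcategory on the disjoint unions of an open collar of $\partial_0$ with at most $k$ copies of $\bfR^d$. A manifold $N$ defines a presheaf $h_N=\Emb_\partial(-,N)$ on $\Disc_{\le k}$, whose values are framed configuration spaces of $N$.

Suppose that $P$ is obtained from a collar of $\partial_0$ by attaching finitely many handles and removing the free part of the boundary. If all handles have index at most $d-3$, then the connectivity of
\begin{equation}\label{equ:calculus}
\Emb_\partial(P,N)\lra\Map(h_P,h_N)
\end{equation}
tends to infinity with $k$. This is the convergence theorem of Goodwillie, Klein, and Weiss \cite{GW,GK}, in the formulation of \cite[Sec.\,9]{BdBW}. The following is the handle induction of \cite{WeissEmbeddings}.

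\begin{lem}\label{lem:finite}
The presheaf $h_P$ is finite.
\end{lem}
\begin{proof}
If $A_0,\ldots,A_k$ are disjoint closed subsets of $P$ away from $\partial_0$, then every configuration of at most $k$ points misses one of them. Hence $h_P$ is the colimit of the presheaves $h_{P\setminus A_S}$, where $A_S=\bigcup_{i\in S}A_i$ for nonempty $S\subset\{0,\ldots,k\}$. Let $q$ be the largest index of a handle. If $q>0$, choose the $A_i$ to be parallel cocores of a $q$-handle. Then each $P\setminus A_S$ has fewer $q$-handles and none of larger index. If $q=0$, then either $h_P$ is representable, or we can choose the $A_i$ to be $k+1$ of the $0$-handles. The claim follows by induction.
\end{proof}

\begin{cor}\label{cor:embthin}
If $N$ is compact and simply connected, $d\ge6$, and the handles of $P$ have index at most $d-3$, then $\Emb_\partial(P,N)$ is thin for any base point.
\end{cor}
\begin{proof}
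The values of $h_N$ are equivalent to compact manifolds with finite fundamental groups, so the target of \eqref{equ:calculus} is thin by Lemma~\ref{lem:finite}. The source is the limit of these spaces over $k$, and each of its homotopy groups is attained at a finite stage.
\end{proof}

We also need a framed variant. Fix a framing along $\partial_0$ and let $\Fr(P)$ be the space of framings extending it. Framed manifolds form an $\infty$-category whose mapping spaces are the homotopy fibres of $\Emb_\partial(P,N)\ra\Fr(P)$. Presheaves on framed discs are the same as presheaves on discs over $\Fr$, and $\Fr(P)\simeq\Map(h_P,\Fr)$ for $k\ge1$ because $\Fr(P)$ is a space of sections. The framed version of \eqref{equ:calculus} is thus obtained by taking fibres over $\Fr(P)$, and is equally connected. Lemma~\ref{lem:finite} holds with the same proof, and the values of $h_N$ are now the ordinary ordered configuration spaces.

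\section{The derivative of a homeomorphism}\label{sec:derivative}
This section proves Theorem~\ref{thm:hprinciple}. Let $M$ be as in its statement, with $M^\circ=M\setminus\interior(D)$ for a disc $D$ in the interior. Embeddings and bundle maps are relative to $\partial M$ and based at the inclusion. A superscript $t$ indicates the topological version.

The manifold $M^\circ$ need not be built from $\partial M$ by handles of index at most $d-3$, so Corollary~\ref{cor:embthin} does not apply to it directly. We get around this with the handle trading that underlies the tangential $2$-type invariance in \cite{KKDisc}.

\begin{lem}\label{lem:trading}
The space of smooth embeddings $\Emb_\partial(M^\circ,M)$ is thin.
\end{lem}
\begin{proof}
As $M$ is spin, generators of $\pi_2M$ are represented by disjoint embedded spheres with trivial normal bundle. Connecting their neighbourhoods to $D$ yields a submanifold $N\cong\natural^b(S^2\times D^{d-2})$ in the interior of $M$, with $D\subset\interior(N)$, such that $(M,N)$ is $2$-connected. Put $C=M\setminus\interior(N)$. The pair $(C,\partial N)$ is $2$-connected by general position. Since $d\ge6$, Wall's theorem on geometrical connectivity \cite{Wall} shows that $C$ is built from $\partial N$ by handles of index at least $3$, and hence from $\partial M$ by handles of index at most $d-3$. The base of the fibre sequence
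\begin{equation}\label{equ:trading}
\Emb_\partial(N^\circ,N)\lra\Emb_\partial(M^\circ,M)\lra\Emb_\partial(C,M)
\end{equation}
is therefore thin by Corollary~\ref{cor:embthin}.

Now embed $N$ into a $d$-disc $D'$. The pair $(D',N)$ is also $2$-connected, so there is a sequence like \eqref{equ:trading} for $D'$, with the same fibre and with thin base. Its total space is a space of collars of $\partial D'$ and thus contractible. Hence $\Emb_\partial(N^\circ,N)$ is thin, and so is the total space of \eqref{equ:trading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hprinciple}]
Consider the diagram
\[
\begin{tikzcd}[column sep=0.6cm]
\Emb_\partial(M^\circ,M)\rar\dar&\Emb^t_\partial(M^\circ,M)\dar&\Homeo_\partial(M)\lar\\
\Bun_\partial(TM^\circ,TM)\rar&\Bun^t_\partial(TM^\circ,TM)&
\end{tikzcd}
\]
whose vertical maps take derivatives. The right-hand map is an equivalence on base components: by isotopy extension \cite{EK} its fibre is $\Homeo_\partial(D)$, which is contractible by the Alexander trick. By smoothing theory for embeddings \cite{BL74,Lashof}, the square induces an equivalence between the base components of its vertical fibres. The upper left corner is thin by Lemma~\ref{lem:trading}. The lower left corner is thin since it is a space of sections with fibre the frame bundle of $M$. It follows that the top map in
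\[
\begin{tikzcd}
\Homeo_\partial(M)\rar\dar&\Bun^t_\partial(TM^\circ,TM)\dar\\
\hAut_\partial(M)\rar&\Map_\partial(M^\circ,M)
\end{tikzcd}
\]
has thin fibre. Both spaces in the bottom row are thin, so the total fibre of this square is thin. The induced map on vertical fibres is $\der$, so the total fibre is $F$.
\end{proof}

\section{Self-embeddings and Euclidean bundles}\label{sec:embeddings}
We turn to Theorem~\ref{thm:section}, for which it suffices to treat $d=6$. This section constructs maps to the base component
\[B=\Omega^6_0(\G/\Top(6)).\]
This is a simple space, and it has finite type by Kupers' theorem that $\oB\Top(d)$ has finite type for $d\neq4,5,7$ \cite{Kupers}. For $k\ge2$, looping the $k$th Hirzebruch class gives a class $\ell_k\in\oH^{4k-6}(B;\bfQ)$.

\subsection{The moduli space}
Let $W=\sharp^g(S^3\times S^3)\setminus\interior(D^6)$ with $g\ge3$. Fix a framing of $W$ and a $5$-disc $\partial_0\subset\partial W$. Let $\Emb^{\cong}(W)$ be the monoid of self-embeddings that are the identity near $\partial_0$ and are isotopic, through such embeddings, to an element of $\Diff_\partial(W)$. We define $E_g$ as the component of the fixed framing in the homotopy quotient of $\Fr(W)$ by $\Emb^{\cong}(W)$. Thus $\Omega E_g$ is a union of components of the monoid of framed self-embeddings of $W$.

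The action on $H=\oH_3(W;\bfZ)$ maps $\pi_1E_g$ to $\Gamma_g=\Sp_{2g}(\bfZ)$.

\begin{lem}\label{lem:mcg}
The map $\pi_1E_g\ra\Gamma_g$ is injective and its image has finite index.
\end{lem}
\begin{proof}
We have $\pi_1\Fr(W)\cong\Hom(H,\pi_4\SO(6))=0$, so $\pi_1E_g$ is the stabiliser in $\pi_0\Emb^{\cong}(W)$ of a point in the $\Hom(H,\pi_3\SO(6))$-torsor $\pi_0\Fr(W)$. By Kreck \cite{Kreck}, the map $\pi_0\Diff_\partial(W)\ra\Gamma_g$ is surjective, and its kernel is an extension of $\Hom(H,S\pi_3\SO(3))$ by $\Theta_7$. Here $S\pi_3\SO(3)\cong\bfZ$ is the image of $\pi_3\SO(3)$ in $\pi_3\SO(4)$.

The subgroup $\Theta_7$ consists of diffeomorphisms supported in a disc. These are trivial as self-embeddings, as one sees by moving the disc to the free part of the boundary. The quotient $\Hom(H,S\pi_3\SO(3))$ records derivatives along embedded spheres. It acts on $\pi_0\Fr(W)$ by translation through $S\pi_3\SO(3)\ra\pi_3\SO(6)$, which is injective with finite cokernel. The kernel of $\pi_0\Emb^{\cong}(W)\ra\Gamma_g$ therefore acts freely and with finitely many orbits, which implies the claim.
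\end{proof}

\subsection{The map to $B$}
The inclusion $\Gamma_g\subset\Sp_{2g}(\bfR)\simeq\mathrm{U}(g)$ defines the Hodge bundle $\mathcal{H}$ over $\oB\Gamma_g$. We consider the classes
\begin{equation}\label{equ:sigma}
\sigma_k=2^{2k-3}\ch_{2k-3}(\overline{\mathcal{H}}-\mathcal{H})=-2^{2k-2}\ch_{2k-3}(\mathcal{H})\in\oH^{4k-6}(\oB\Gamma_g;\bfQ).
\end{equation}
They are compatible with increasing $g$, additive under orthogonal sums, and change sign when the form is negated. The family signature theorem \cite[Sec.\,2.5]{RW} says that, for an oriented topological bundle $\pi$ of closed $6$-manifolds, the fibre integral of the $k$th Hirzebruch class of the vertical tangent bundle $T_\pi$ is the class $\sigma_k$ of the local system of middle cohomology groups.

The construction in the next proof goes back to Weiss \cite{WeissPontryagin}.

\begin{prop}\label{prop:map}
There is a map $f\colon E_g\ra B$ such that $f^*\ell_k$ is the pullback of $\sigma_k$ for all $k\ge2$.
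\end{prop}
\begin{proof}
By isotopy extension and the Alexander trick, $\Homeo_\partial(W)$ is equivalent to the topological analogue of $\Emb^{\cong}(W)$ (cf.\ \cite[Sec.\,4]{Kupers}). Hence $E_g$ carries a topological $W$-bundle with trivialised boundary, and a trivialisation of its vertical tangent bundle. Gluing in $E_g\times D^6$ gives a bundle $\pi\colon P\ra E_g$ of closed manifolds for which $T_\pi$ is trivialised outside the discs. So $T_\pi\cong c^*\zeta$, where $c\colon P\ra E_g\times S^6$ collapses the complement of the discs and $\zeta$ is an $\bfR^6$-bundle that is trivialised over $E_g\times\{\infty\}$. It is classified by a map
\[f_0\colon E_g\lra\Omega^6\BSTop(6).\]

We claim that $f_0$ becomes null in $\Omega^6\BSG$. This space has finite homotopy groups, so it suffices to check this after pulling back to a finite complex. For a point $x$ of the base, the Thom spectrum of $-\zeta_x$ sits in a cofibre sequence
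\[S^{-1}\lra S^{-6}\lra(S^6)^{-\zeta_x}\lra S^0.\]
As $x$ varies, the spheres form constant families. The attaching maps form a map to $\Omega^5Q_0S^0\simeq\Omega^5\SG\simeq\Omega^6\BSG$ which, up to sign, classifies the stable spherical fibration of $\zeta$. The parametrised Pontryagin--Thom construction, followed by $c$, gives a family of maps
\[S^0\lra P_x^{-T_\pi}\lra(S^6)^{-\zeta_x}\]
of degree one on the top cell. The cofibre sequence thus splits fibrewise, and the claim follows.

Choose a lift of $f_0$ to $\Omega^6(\G/\Top(6))$ and translate it into the base component. This defines $f$. Since $c$ has fibrewise degree one, $f^*\ell_k$ is the fibre integral of the $k$th Hirzebruch class of $T_\pi$, which is $\sigma_k$.
\end{proof}

\section{Infinitesimal congruence subgroups}\label{sec:infinitesimal}
The goal of this section is to descend the maps $f$ from $E_g$ to $\oB\Gamma_g$, as far as this is possible. We write $\BSp(R)^+$ for the colimit of the plus-constructions $\BSp_{2g}(R)^+$, an infinite loop space, and $\tau_{\le m}$ for Postnikov truncation.

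\begin{thm}\label{thm:realisation}
Let $T$ be a finite connected complex and $y\colon T\ra\BSp(\bfZ)^+$ a map that becomes null in $\BSp(\widehat{\bfZ})^+$. For each $m\ge2$, there is a map $a\colon T\ra L\tau_{\le m}B$ such that
\[a^*\ell_k=y^*\sigma_k\in\oH^{4k-6}(T;\bfQ_p)\quad\text{whenever }0<4k-6\le m.\]
\end{thm}

\subsection{Ultrapowers}
It is convenient to replace the tower of congruence subgroups by a single group. Fix a nonprincipal ultrafilter $\mathcal{U}$ on the natural numbers, and write
\[\us{Y}=\mathrm{colim}_{U\in\mathcal{U}}\,Y^U\]
for the ultrapower of a set, group, ring, or space $Y$. This functor preserves finite limits, commutes with homotopy groups, and receives a diagonal map $Y\ra\us{Y}$.

Taking residues gives a surjection $\us{\bfZ}\ra\widehat{\bfZ}$, whose kernel $J=\bigcap_NN\cdot\us{\bfZ}$ is a $\bfQ$-vector space. The group $\us{\bfZ}/\bfZ$ is a $\bfQ$-vector space too, and $\us{A}=A$ for finite $A$. For a finitely generated abelian group $A$, it follows that
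\begin{enumerate}[label=(U\arabic*)]
\item\label{item:U1} the group $\us{A}/A$ is uniquely divisible, and
\item\label{item:U2} the map $A\ra A\otimes\bfZ_p$ extends uniquely to a homomorphism $\us{A}\ra A\otimes\bfZ_p$, which is surjective with uniquely $p$-divisible kernel.
\end{enumerate}
By \ref{item:U1}, the diagonal of a connected simple space $Y$ of finite type is a $p$-equivalence. We obtain a natural map
\[\varepsilon\colon\us{Y}\lra L(\us{Y})\simeq LY.\]
For a group $\Lambda$, we call $I(\Lambda)=\bigcap\us{\Lambda'}\subset\us{\Lambda}$ the \emph{infinitesimal subgroup}, where $\Lambda'\subset\Lambda$ runs through the subgroups of finite index. It does not change when $\Lambda$ is replaced by such a subgroup.

\subsection{Lifting the infinitesimal subgroup}

\begin{prop}\label{prop:lifting}
Let $X$ be a finite presheaf whose values are $1$-connected of finite type, and let $E\ra\oB\Aut(X)$ be the covering associated to a subgroup $\Lambda\subset\pi_0\Aut(X)$. Then there is a space $\Phi$ with a $p$-equivalence $\Phi\ra\oB I(\Lambda)$ and a commutative square
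\[
\begin{tikzcd}
\Phi\rar\dar&\us{E}\dar\\
\oB I(\Lambda)\rar&\oB\us{\Lambda}.
\end{tikzcd}
\]
\end{prop}
\begin{proof}
As ultrapowers preserve finite products, the action of $\Omega E$ on $X$ induces an action of $\us{\Omega E}$ on the objectwise ultrapower $\us{X}$, and hence on $L(\us{X})\simeq LX$. This is classified by a map
\[\rho\colon\us{E}\lra\oB\Aut(LX)\]
that extends the evident map on $E$. We have $\Map(LX,LX)\simeq\Map(X,LX)$. By Lemma~\ref{lem:completion} and \ref{item:U2}, the map $\rho$ is therefore surjective on $\pi_i$ with uniquely $p$-divisible kernel for all $i\ge2$. The base component $\Phi'$ of its fibre thus has uniquely $p$-divisible higher homotopy groups, and its fundamental group is the kernel of $\pi_1(\rho)$.

We claim that this kernel contains $I(\Lambda)$. Write $\eta_s\colon X\ra F_sX$ for the canonical map. The two maps
\[\us{X}\xrightarrow{\ \varepsilon\ }LX\lra F_sX\qquad\text{and}\qquad\us{X}\xrightarrow{\ \us{\eta_s}\ }\us{F_sX}\simeq F_sX\]
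agree, since both extend $\eta_s$ along the objectwise $p$-equivalence $X\ra\us{X}$. So if $\lambda\in\us{\Lambda}$ is represented by a sequence $(\lambda_n)$, then the image of $\rho(\lambda)$ in the finite set $\pi_0\Map(X,F_sX)$ is $[\eta_s\circ\lambda_n]$ for $\mathcal{U}$-almost all $n$. The stabiliser of $[\eta_s]$ under precomposition has finite index in $\Lambda$, so for $\lambda\in I(\Lambda)$ this image is $[\eta_s]$. As this holds for all $s$, Lemma~\ref{lem:completion}\,(ii) shows that $\rho(\lambda)$ is trivial.

Let $\Phi\ra\Phi'$ be the covering associated to $I(\Lambda)$. Its universal cover is $\bfF_p$-acyclic, so $\Phi\ra\oB I(\Lambda)$ is a $p$-equivalence.
\end{proof}

We have $\us{\Gamma_g}=\Sp_{2g}(\us{\bfZ})$. The group $Q_g=\Sp_{2g}(\widehat{\bfZ})$ is generated by root elements, by Gaussian elimination over the local rings $\bfZ_q$ for all primes $q$ simultaneously. It is thus perfect for $g\ge3$, and there is an extension
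\[1\lra I_g\lra\us{\Gamma_g}\lra Q_g\lra1.\]
By the congruence subgroup property \cite{BMS}, its kernel is $I_g=I(\Gamma_g)$.

\begin{cor}\label{cor:lifting}
For $g\ge3$ and $m\ge2$, there is a map $\varphi\colon\oB I_g\ra L\tau_{\le m}B$ with the following property. There are an integer $c\neq0$ and, for $0<4k-6\le m$, classes
\[\omega_k\in\oH^{4k-6}(L\tau_{\le m}B;\bfZ_p)\quad\text{and}\quad s_k\in\oH^{4k-6}(\oB\us{\Gamma_g};\bfZ_p)\]
such that $\varphi^*\omega_k=s_k|_{\oB I_g}$, and whose restrictions to $B$ and $\oB\Gamma_g$ are rationally $c\cdot\ell_k$ and $c\cdot\sigma_k$.
\end{cor}
\begin{proof}
The manifold $W$ is built from a collar of $\partial_0$ by $3$-handles, and its configuration spaces are $1$-connected of finite type. We apply the framed version of Section~\ref{sec:calculus} to $W$ with its free boundary removed. Using sufficiently many discs, we find that any given truncation of $E_g$ agrees with that of a space $E$ as in Proposition~\ref{prop:lifting}, with $\Lambda=\pi_1E_g$. We have $I(\Lambda)=I_g$ by Lemma~\ref{lem:mcg}. This gives a map $\Phi\ra\us{\tau_{\le m}E_g}$ that covers a $p$-equivalence $\Phi\ra\oB I_g$. The composition
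\[\Phi\lra\us{\tau_{\le m}E_g}\xrightarrow{\ \us{f}\ }\us{\tau_{\le m}B}\xrightarrow{\ \varepsilon\ }L\tau_{\le m}B\]
has local target, so it factors through a map $\varphi$ defined on $\oB I_g$.

The higher homotopy groups of $E_g$ are finitely generated by Lemma~\ref{lem:completion}, and $\pi_1E_g$ is arithmetic, so $E_g$ has finitely generated homology groups. So do $B$ and $\oB\Gamma_g$. By Proposition~\ref{prop:map}, for suitable $c$ the classes $c\cdot\ell_k$ and $c\cdot\sigma_k$ therefore have integral lifts whose pullbacks to $E_g$ agree integrally. Regard these lifts as maps to $K(\bfZ,4k-6)$. Define $\omega_k$ by applying $L$ to the first, and $s_k$ by composing the ultrapower of the second with $\varepsilon$. By naturality of $\varepsilon$, they agree on $\Phi$, and hence on $\oB I_g$.
\end{proof}

\subsection{Stable triviality of the action}
The next lemma is a symplectic version of Charney's excision argument \cite{Charney}. It is akin to Calegari and Emerton's theorem on completed homology \cite{CE}, whose relation to $K$-theory is explained in \cite{Calegari}. From now on, $R$ denotes a finitely generated $\bfZ_p$-module with trivial action.

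\begin{lem}\label{lem:trivialaction}
The image of the restriction $\oH^*(I_{g+1};R)\ra\oH^*(I_g;R)$ consists of $Q_g$-invariant classes.
\end{lem}
\begin{proof}
Let $i\colon I_g\ra I_{g+1}$ be the inclusion. The elements $\gamma\in\us{\Gamma_{g+1}}$ for which $i$ and its conjugate by $\gamma$ induce the same map on cohomology form a subgroup that contains $I_{g+1}$. It suffices to show that this subgroup is everything.

Let $e$ be one of the two new symplectic basis vectors, and $U\subset\us{\Gamma_{g+1}}$ the unipotent radical of its stabiliser. The group $U\cap I_{g+1}$ is a central extension of $J^{2g}$ by $J$, so it is $\bfF_p$-acyclic. The projection
\[(U\cap I_{g+1})\rtimes I_g\lra I_g\]
is thus a $p$-equivalence. Its source is a subgroup of $I_{g+1}$, and both $i$ and its conjugate by any $\gamma\in U$ factor through sections of this projection. So our subgroup contains $U$, for both choices of $e$.

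These two groups contain the root subgroups for all roots that involve the last coordinate. They therefore generate representatives of the Weyl reflections that exchange the last coordinate with any other, and hence all root subgroups. Together with $I_{g+1}$, these generate $\us{\Gamma_{g+1}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realisation}]
Since $T$ is finite, there is $g_0\ge3$ such that $y$ factors through $\oB\Gamma_{g_0}^+$ and becomes null in $\oB Q_{g_0}^+$. Let $A$ be the acyclic fibre of $\oB Q_{g_0}\ra\oB Q_{g_0}^+$. For $g\ge g_0$, put
\[A_g=A\times_{\oB Q_g}\oB\us{\Gamma_g},\]
which fibres over $A$ with fibre $\oB I_g$. Let $\widetilde{T}\ra T$ be the pullback of the acyclic map $\oB\Gamma_{g_0}\ra\oB\Gamma_{g_0}^+$ along $y$. The nullhomotopy provides a lift $\widetilde{T}\ra A_{g_0}$ of the composition $\widetilde{T}\ra\oB\Gamma_{g_0}\ra\oB\us{\Gamma_{g_0}}$.

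Consider the Serre spectral sequences
\[\oH^s(A,*;\oH^t(I_g;R))\Longrightarrow\oH^{s+t}(A_g,\oB I_g;R).\]
By Lemma~\ref{lem:trivialaction}, the restriction from $g+1$ to $g$ factors on the $E_2$-page through the cohomology of $(A,*)$ with constant coefficients, which vanishes. Restriction thus raises the Serre filtration, so
\begin{equation}\label{equ:vanishing}
\oH^j(A_{g+j+1},\oB I_{g+j+1};R)\lra\oH^j(A_g,\oB I_g;R)\quad\text{is zero.}
\end{equation}

Apply Corollary~\ref{cor:lifting} with $g=g_0+(m+1)(m+2)$. We extend $\varphi$ from $\oB I_g$ to $A_g$ by induction over the Postnikov tower of the simple space $L\tau_{\le m}B$, lowering $g$ as we go. There are $m$ obstructions, each lying in a group $\oH^j(A_g,\oB I_g;R)$ with $j\le m+1$. By \eqref{equ:vanishing}, each vanishes after lowering $g$ by $m+2$. We arrive at an extension $\psi\colon A_g\ra L\tau_{\le m}B$ for $g=g_0+m+2$.

The classes $\psi^*\omega_k-s_k$ vanish on $\oB I_g$, so they come from the relative group. By \eqref{equ:vanishing} once more, they vanish on $A_{g_0}$. Finally, the composition $\widetilde{T}\ra A_{g_0}\ra L\tau_{\le m}B$ factors through a map $a$ defined on $T$, because $\widetilde{T}\ra T$ is acyclic. It satisfies $c\cdot a^*\ell_k=c\cdot y^*\sigma_k$ rationally.
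\end{proof}

\section{The proof of Theorem~\ref{thm:section}}\label{sec:proofsection}
From now on, we abbreviate
\[Z=\Omega^6_p(\G/\Top).\]
Its homotopy groups are $\bfZ_p$ in degrees $4k-6$ for $k\ge2$, and vanish otherwise. The $k$th Hirzebruch class takes the value $\pm8$ on a generator of $\pi_{4k}(\G/\Top)$, so it identifies $\pi_{4k-6}Z$ with $\bfZ_p$. We have to find a section of the stabilisation map $q\colon LB\ra Z$.

\subsection{Symplectic $K$-theory}
After inverting $2$, Karoubi's theorem splits the symplectic $K$-theory spectrum of $\bfZ$ into a summand of $K(\bfZ)$ and a spectrum of Witt groups \cite{Karoubi}; see \cite[Thm 1]{CDH} and the discussion following it. The latter gives a factor $V$ of $L\BSp(\bfZ)^+$ whose homotopy groups are $\bfZ_p$ in positive degrees $i\equiv2\pmod4$ and zero otherwise.

In these degrees, the Chern character of the Hodge bundle maps $\pi_iL\BSp(\bfZ)^+$ onto $\bfZ_p$ \cite[Sec.\,1]{FGV}. It vanishes on the other factor, as $K_i(\bfZ)$ is finite. By \eqref{equ:sigma}, we obtain isomorphisms
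\begin{equation}\label{equ:witt}
\sigma_k\colon\pi_{4k-6}V\xrightarrow{\ \cong\ }\bfZ_p\quad\text{for }k\ge2.
\end{equation}

\subsection{The $E_8$-form}

\begin{lem}\label{lem:truncatedsection}
For each $m\ge2$, the map $\tau_{\le m}q$ has a section.
\end{lem}
\begin{proof}
The space $\BSp(\bfZ)^+$ is $1$-connected of finite type, so there is an $(m+1)$-connected map $x\colon T\ra\BSp(\bfZ)^+$ from a finite complex. It factors through $\oB\Gamma_h^+$ for some $h\ge3$. Tensoring a symplectic lattice with the $E_8$-lattice, or with the hyperbolic lattice of rank $8$, defines two homomorphisms
\[\rho_1,\rho_2\colon\Gamma_h\lra\Gamma_{8h}.\]
These two lattices are even and unimodular of the same rank and determinant, so they are isometric over $\widehat{\bfZ}$. Hence $\rho_1$ and $\rho_2$ are conjugate in $Q_{8h}$, and the difference
\[y=\rho_1\circ x-\rho_2\circ x\colon T\lra\BSp(\bfZ)^+\]
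becomes null in $\BSp(\widehat{\bfZ})^+$. Over $\bfR$, the two lattices have signatures $8$ and $0$, so $\rho_1^*\sigma_k=8\sigma_k$ and $\rho_2^*\sigma_k=0$.

Theorem~\ref{thm:realisation} now gives a map $a\colon T\ra L\tau_{\le m}B$ with $\ell_k(a_*u)=8\sigma_k(x_*u)$ for all $u\in\pi_{4k-6}T$ with $4k-6\le m$. It extends over $\tau_{\le m}LT\simeq\tau_{\le m}L\BSp(\bfZ)^+$. By \eqref{equ:witt}, the resulting composition
\[\tau_{\le m}V\lra\tau_{\le m}LB\xrightarrow{\ q\ }\tau_{\le m}Z\]
is an isomorphism on homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
The stabilisation map has a section if and only if the connecting map $Z\ra\Omega^5_p(\Top/\Top(6))$ is null. As the target is local, this can be tested on $\Omega^6_0(\G/\Top)$, which has a CW structure with finite skeleta. By Lemma~\ref{lem:truncatedsection}, the map from each skeleton to $Z$ lifts along $q$, so the connecting map is null on each skeleton. The base component of its target is the $p$-completion of a simple space of finite type and receives no phantom maps \cite{Sullivan}, so the connecting map is null.
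\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proofmain}
We prove Theorem~\ref{thm:main} in the following slightly more general form.

\begin{thm}\label{thm:technical}
Let $M$ be a compact smooth simply connected spin manifold of dimension $d\ge6$. Assume that $d\ge11$ or that $M^\circ$ admits six linearly independent vector fields. Then $\Omega^8_p\cS(M)\ra\Omega^8_p\widetilde{\cS}(M)$ has a section which is a double loop map.
\end{thm}

Put $K=M^\circ/\partial M$, which is $M^\circ_+$ if $M$ is closed, and $X=\Map_*(K,Z)$. In the topological surgery exact sequence of $M$ \cite[Essay V]{KS}, the surgery obstruction
\[\pi_j\Map_\partial(M,\G/\Top)\lra L_{d+j}(\bfZ)\]
restricts to an isomorphism on the normal invariants supported in the disc $D$. The normal invariant $\widetilde{\cS}(M)\ra\Map_*(K,\G/\Top)$ is therefore an isomorphism on $\pi_j$ for $j\ge2$, and
\begin{equation}\label{equ:surgery}
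\Omega^6_p\widetilde{\cS}(M)\simeq X.
\end{equation}
We write $\iota\colon Z\ra\Omega^6_p\BSTop$ for the map that forgets the fibre homotopy trivialisation.

\subsection{From normal invariants to the gauge group}
Note that $\cG(M)$ is the loop space of $\Map_\partial(M^\circ,\BSTop(d))$ at the tangent bundle. Stabilising and subtracting $TM$ thus defines a map $\Omega^5_p\cG(M)\ra\Map_*(K,\Omega^6_p\BSTop)$.

\begin{lem}\label{lem:gauge}
The map $\iota_*\colon X\ra\Map_*(K,\Omega^6_p\BSTop)$ has a pointed lift to $\Omega^5_p\cG(M)$.
\end{lem}
\begin{proof}
For $v\in\BSO(d)$, let $\cY_v$ be the space of pointed lifts of $\iota$ along the map
\[\Omega^6_p(\BSTop(d),v)\lra\Omega^6_p\BSTop\]
that stabilises and subtracts $v$. The spaces $\cY_v$ are $L$-local and form the fibres of a fibration $\cY\ra\BSO(d)$. It suffices to find a section of its pullback to $M^\circ$, since we can then apply the lifts pointwise.

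Theorem~\ref{thm:section} provides a pointed lift of $\iota$ to $\Omega^6_p\BSTop(6)$. Taking the Whitney sum with $w\in\BSO(d-6)$ turns it into a point of $\cY_{w\oplus\bfR^6}$, continuously in $w$. So there is a map $\BSO(d-6)\ra\cY$ over $\BSO(d)$. This proves the claim if $M^\circ$ has six independent vector fields.

If $d\ge11$, let $r$ be the odd one among $d-6$ and $d-7$. The map $\BSO(r)\ra\cY$ factors through the fibrewise localisation of $\BSO(r)\ra\BSO(d)$, whose fibre is $L(\SO(d)/\SO(r))$. For odd $d$, the $\bfF_p$-cohomology of this Stiefel manifold is exterior on generators of degrees at least $2r+1$. For even $d$, there is one further generator of degree $d-1$. As $2r\ge d-2$, the localised fibre is $(d-2)$-connected. The manifold $M^\circ$ has nonempty boundary, so it is equivalent to a complex of dimension at most $d-1$, and a section exists.
\end{proof}

\subsection{Detecting normal invariants}
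We shall know the normal invariants of our bundles only after composing with $\iota$. This loses information on homotopy groups with torsion, but it does not in families over $\CP^\infty$.

\begin{lem}\label{lem:injective}
For every finite pointed complex $K'$, the homomorphism
\[\iota_*\colon[\CP^\infty\wedge K',Z]\lra[\CP^\infty\wedge K',\Omega^6_p\BSTop]\]
is injective.
\end{lem}
\begin{proof}
Under Sullivan's equivalence $\G/\Top\half\simeq\BSO^\otimes\half$, the map from $\SG$ is induced by the unit of $\KO$, up to inversion \cite[Ch.\,4--5]{MM}. As $p$ is odd, an element of the kernel is thus determined by a class
\[w\in\widetilde{K}^0(\CP^\infty\wedge P^6\wedge K')\cong t\cdot A[[t]],\qquad A=\widetilde{K}^0(P^6\wedge K'),\]
that comes from stable cohomotopy. In particular, $w$ is fixed by the Adams operation $\psi^{1+p}$. This operation acts by an automorphism on the finitely generated $\bfZ_p$-module $A$, and sends $t$ to $(1+t)^{1+p}-1$.

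Suppose that $w\neq0$, and let $r$ be maximal such that $w$ has coefficients in $p^rA$. Some power of $\psi^{1+p}$ acts trivially on the finite $\bfF_p$-vector space $p^rA/p^{r+1}A$. Projecting to a suitable coordinate, we find a nonzero series $\bar{w}\in t\cdot\bfF_p[[t]]$ that is invariant under $t\mapsto(1+t)^n-1$, where $n>1$ is a power of $1+p$. This substitution is an automorphism of $\bfF_p((t))$ of infinite order that fixes the subfield $\bfF_p((\bar{w}))$. But $\bfF_p((t))$ is a finite extension of this subfield, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:technical}}
The universal cover $X\langle1\rangle$ of the base component of $X$ is a $1$-connected infinite loop space. The map $\der$ induces a fibre sequence
\[\Omega^6_p\cS(M)\lra\Omega^5_p\cG(M)\lra\Omega^4_pF,\]
and $F$ is thin by Theorem~\ref{thm:hprinciple}. By Lemma~\ref{lem:null}, the restriction to $X\langle1\rangle$ of the map from Lemma~\ref{lem:gauge} lifts to a pointed map
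\[s\colon X\langle1\rangle\lra\Omega^6_p\cS(M).\]
Let $\phi\colon X\langle1\rangle\ra X$ be its composition with the map to $\Omega^6_p\widetilde{\cS}(M)$ and \eqref{equ:surgery}. The stable bundle that underlies the normal invariant of a family of homotopy equivalences is, up to sign, the difference of the vertical tangent bundles. After replacing $s$ by its negative if necessary, we thus have $\iota_*\circ\phi\simeq\iota_*|_{X\langle1\rangle}$.

We claim that $\phi$ is the identity on $\pi_i$ for $i\ge2$. A class $\eta\in\pi_iX$ is a map $S^2\wedge K'\ra Z$, where $K'=\Sigma^{i-2}K$. It extends over $\CP^\infty\wedge K'$: the space $Z$ is a retract of $\Omega^6_p\mathrm{BU}$, and every class in the $p$-adic $K$-theory of $S^2\wedge K'$ is divisible by the Bott class, which extends over $\CP^\infty$. So $\eta$ extends to a map $\bar\eta\colon\Sigma^{i-2}\CP^\infty\ra X\langle1\rangle$. The maps $\phi\circ\bar\eta$ and $\bar\eta$ agree after applying $\iota_*$, so they are homotopic as maps to $X$ by Lemma~\ref{lem:injective}. Restricting to $S^i$ gives $\phi_*\eta=\eta$.

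Hence $\Omega^2\phi$ is an equivalence of double loop spaces, and $\Omega^2s\circ(\Omega^2\phi)^{-1}$ is the required section. Adding it to the inclusion of the fibre gives the product decomposition of Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The higher homotopy groups of $\cG(M)$ are finitely generated by \cite{Kupers}, so Theorem~\ref{thm:hprinciple} shows that $\pi_j\cS(M)$ is finitely generated for $j\ge3$. So is $\pi_j\widetilde{\cS}(M)\cong\pi_j\Map_*(K,\G/\Top)$, which becomes $\KO^{-j}(M^\circ,\partial M)\half$ after inverting $2$. For $j\ge8$, Theorem~\ref{thm:main} shows that $\pi_j\cS(M)\ra\pi_j\widetilde{\cS}(M)$ is split surjective after tensoring with $\bfZ_p$, for every odd $p$. By finite generation, it is split surjective after inverting $2$, and the decomposition follows from the long exact sequence of \eqref{equ:fundamental}. For $d\ge31$, the remaining degrees lie in Igusa's range and are covered by \cite{BL82}; see also \cite[Sec.\,1]{WW}.
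\end{proof}

\begin{rem}\label{rem:smooth}
Lemma~\ref{lem:null} also shows that the smooth analogue of Theorem~\ref{thm:main} fails for $M=D^d$, after any number of loopings. By Morlet's theorem (see \cite{BL74}), it would give a section of
\[\Omega^r_p(\Top(d)/\oO(d))\lra\Omega^r_p(\Top/\oO)\]
for large $r$. The map $\Top(d)/\oO(d)\ra\G/\oO$ factors through $\hAut_*(S^d)/\oO(d)$, whose loop space is thin, whereas $\Top/\oO$ is an infinite loop space. So $\pi_n(\Top/\oO)\ra\pi_n(\G/\oO)$ would vanish $p$-locally for all large $n$. This is false, as the cokernel of the $J$-homomorphism has $p$-torsion in arbitrarily large degrees.
\end{rem}

\end{document}
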